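# Tracy–Widom fluctuations for the frozen boundary of alternating sign matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find a Fredholm Pfaffian formula for the probability that a uniformly random alternating sign matrix vanishes on a given rectangular corner. From it we deduce that, at every point of the arctic curve other than the points of tangency, the frozen boundary has fluctuations of order $N^{1/3}$ with the GUE Tracy–Widom law. The derivation involves a contour integral ansatz resembling the one used by Ortmann, Quastel and Remenik for half-flat ASEP. As in their work, the resulting series contains a double product that is not a determinant. At the ice point this product combines exactly with the other factors into one Pfaffian, which makes the asymptotics rigorous.

## 1. Introduction

An alternating sign matrix (ASM) of size $N$ is an $N\times N$ matrix with entries in $\{0,1,-1\}$ in which the nonzero entries of each row and column alternate in sign and sum to 1. We choose one uniformly at random. This is the six-vertex model with domain wall boundary conditions at the ice point. For $1\le s,p\le N-1$, let
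$$E_N(s,p)=\mathbb P\big(\text{the block formed by the first $s$ rows and the last $p$ columns is zero}\big).$$
These probabilities describe the boundary of the frozen region in the top right corner. The other corners are equivalent by symmetry.

On the scale $N$, this boundary converges to an arc of the ellipse $x(1-x)+y(1-y)+xy=1/4$. This was predicted by Colomo and Pronko [8] and proved by Aggarwal [1]. The limit shape inside the curve is treated in the recent preprint [4]. Where the curve touches the sides of the square, the fluctuations are given by the GUE corners process [13].

At all other points the fluctuations are conjectured to be of order $N^{1/3}$, with the GUE Tracy–Widom distribution $F_{\rm GUE}$ of [22]; see [2, 9] and the simulations in [16, 20]. At the free fermion point of the six-vertex model this is a theorem of Johansson [15], whose proof uses a determinantal structure that is not available for uniform ASMs. The closest rigorous result is due to Ayyer, Chhita and Johansson [2]. They proved that the size of the largest zero *triangle* in a corner has GOE Tracy–Widom fluctuations. That quantity is an extremum over the whole boundary, and it does not give the law of the boundary at a point.

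To describe what is known about $E_N(s,p)$, let $h_N(z)=\mathbb E[z^{k-1}]$, where $k$ is the position of the 1 in the first row. By the refined ASM theorem [23],
$$h_{n+1}(z)=\binom{3n+1}{n}^{-1}\sum_{k=0}^n\binom{n+k}{n}\binom{2n-k}{n}z^k. \tag{1.1}$$
Put
$$c(z,z')=1-z+zz',\qquad \Xi(\vec z)=\det\big[z_i^{s-l}(z_i-1)^{l-1}h_{N-s+l}(z_i)\big]_{i,l=1}^s .$$
Throughout, circles are positively oriented, and contour integrals include a factor $1/(2\pi\mathrm i)$ for each variable. The symbol $\oint$ denotes integration over small circles around 0.

**Theorem 1.1** (Colomo and Pronko [7]).
$$E_N(s,p)=\oint d\vec z\ \frac{\Xi(\vec z)}{\prod_{i<l}c(z_i,z_l)}\prod_{i=1}^s\frac{1}{z_i^{N-p}(1-z_i)^{s-i+1}} .$$

Near the arctic curve, the number of integrations here is of order $N$. For $s=p$, Colomo and Pronko [9, 10] conjectured that the integral equals a certain determinant, and they derived the Tracy–Widom law from that conjecture. Their conjecture is also the subject of the recent preprint [11]. It concerns square blocks only, and hence only the midpoint of the arc. We do not use it.

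Our first result covers all rectangles. Let $\eta=h_{N+1}(0)$, and define
$$H_\pm(u,v)=u(1-v)h_N(u)h_{N+1}(v)\pm v(1-u)h_{N+1}(u)h_N(v),$$
$$K_-(u,v)=\frac{H_-(u,v)}{\eta\,c(u,v)c(v,u)},\qquad K_+(u,v)=\frac1{u+v-uv}\left[\frac{H_+(u,v)}{\eta\,(1-u-v)}-(uv)^N\right].$$
The singularity of $K_+$ along $u+v-uv=0$ is removable; see (4.4).

**Theorem 1.2.** *For $1\le s,p\le N-1$,*
$$E_N(s,p)=\sum_{j=0}^s\frac{(-1)^j}{j!}\oint d\vec a\,d\vec b\ \operatorname{Pf}\begin{bmatrix}-K_-(b_i,b_l)&K_+(b_i,a_l)\\-K_+(b_l,a_i)&K_-(a_i,a_l)\end{bmatrix}_{i,l=1}^j\ \prod_{i=1}^j\frac{(1-a_i)^p(1-b_i)^s}{a_i^s\,b_i^p\,(1-a_i-b_i)}. \tag{1.2}$$

For example, (1.2) gives $E_4(2,2)=(42-40+2)/42$ and $E_5(2,3)=(429-459+44)/429$. These agree with the direct counts $2\cdot2$ and $2\cdot7$ of block diagonal ASMs.

To state the asymptotics, let $R(u)=\sqrt{1-u+u^2}$. The arc of the arctic curve is parametrized by $\theta\in(0,1)$ through
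$$x(\theta)=1-\frac{2-\theta}{2R(\theta)},\qquad y(\theta)=x(1-\theta)=1-\frac{1+\theta}{2R(\theta)} .$$

**Theorem 1.3.** *Fix $\theta\in(0,1)$, and let*
$$\delta=2R(\theta)\left(\frac{\theta(1-\theta)}{3N}\right)^{1/3}.$$
*Let $p=x(\theta)N+\tilde p$ and $s=y(\theta)N+\tilde s$ be integers with $\tilde p,\tilde s=O(N^{1/3})$, and suppose that*
$$-\delta\left(\frac{\tilde p}{\theta}+\frac{\tilde s}{1-\theta}\right)\longrightarrow t\in\mathbb R .$$
*Then $E_N(s,p)\to F_{\rm GUE}(t)$ as $N\to\infty$.*

In particular, let $L_N$ be the width of the widest zero block in the corner with $\lfloor y(\theta)N\rfloor$ rows, and let $\ell_N$ be the side of the largest zero square there. Then
$$\frac{\delta}{\theta}\big(x(\theta)N-L_N\big)\qquad\text{and}\qquad \frac{2^{4/3}3^{1/6}}{N^{1/3}}\Big(\big(1-\tfrac{\sqrt3}2\big)N-\ell_N\Big)$$
both converge in distribution to $F_{\rm GUE}$. The second statement is the prediction of [9]. Convergence of the whole boundary to the Airy$_2$ process is not proved here.

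The method has parallels with the work of Ortmann, Quastel and Remenik [18] on half-flat ASEP, which builds on [3]. They multiply the two-body Bethe factor by an additional cross factor, chosen so that the integral reproduces data supported on a half-line. A residue expansion then yields a series that resembles a Fredholm determinant but contains an extra double product. They point out that their asymptotics would become rigorous, by Hadamard's bound, if this product could be turned into a determinant. For flat data they later obtained a Pfaffian [19].

We obtain a similar series for the half-line condition that defines $E_N(s,p)$. The factor $c(z,z')$ vanishes when $z'=\sigma z$, where
$$\sigma z=1-1/z .$$
This map has order three, so the role of the ASEP parameter $\tau$ is played by a cube root of unity. The double product is then a ratio of two Cauchy determinants, and identities of Okada [17] turn the integrand into a Pfaffian at finite $N$.

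*Outline.* Section 2 sets up the ansatz. Section 3 converts it into a series whose $j$th term involves $2j$ integrations. Theorem 1.2 is proved in Section 4, and Theorem 1.3 in Section 5.

## 2. Contour integral ansatz

The sum of the first $s$ rows of an ASM is the indicator of a set of columns $r_1<\dots<r_s$. These sets interlace as $s$ varies. Hence, with $r=N-p$,
$$E_N(s,p)=\mathbb P(r_s\le r).$$
Give row $i$ the weight $z_i^{\nu_i}c(z_i,z_i)^{\mu_i}$. Here $\mu_i$ is the number of entries $-1$ in the row, and $\nu_i$ is the number of its zeros for which the sum of the entries to the left equals the sum of the entries above. Write $\Delta(\vec z)=\prod_{i<l}(z_l-z_i)$ and
$$\Psi_{\vec r}(\vec z)=\sum_{\pi\in S_s}\operatorname{sgn}(\pi)\prod_{i<l}c(z_{\pi(i)},z_{\pi(l)})\prod_i z_{\pi(i)}^{r_i-1}.$$

We use two known facts. The first is the coordinate Bethe ansatz; see [6] or [12, Theorem 3.1]. The second is the partially homogeneous limit of the Izergin–Korepin determinant [14], computed in [7, 8].

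**Proposition 2.1.**

1. *The total weight of all choices of the first $s$ rows with a given $\vec r$ is $\Psi_{\vec r}(\vec z)/\Delta(\vec z)$.*
2. *The expected product of the weights of the first $s$ rows of a uniform ASM is $\Xi(\vec z)/\Delta(\vec z)$.*

Let $B(\vec r)$ be the number of choices for the remaining rows, divided by the number of ASMs. All weights equal 1 at $\vec z=(1,\dots,1)$. Therefore
$$\Xi=\sum_{\vec r}B(\vec r)\Psi_{\vec r},\qquad E_N(s,p)=\lim_{\vec\zeta\to(1,\dots,1)}\frac1{\Xi(\vec\zeta)}\sum_{\vec r:\,r_s\le r}B(\vec r)\Psi_{\vec r}(\vec\zeta). \tag{2.1}$$

We look for an integral that produces the indicator of $r_s\le r$. Let $\Gamma$ be the circle $|z|=3$, and let $\gamma$ be the circle $|z-1|=1/10$. Since $c(z,z')=1-z(1-z')$, we have $c(z,z')\ne0$ whenever each argument lies on $\Gamma$, on $\gamma$ or inside $\gamma$. The same holds when $|z|\ge9/10$ and $|z'|\ge3$.

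Fix distinct points $\zeta_1,\dots,\zeta_s\neq1$ inside $\gamma$. As the additional factor we take Izergin's determinant
$$\mathfrak I(\vec z)=\prod_{i,l=1}^sc(z_i,\zeta_l)\,\det\left[\frac1{(z_i-\zeta_l)\,c(z_i,\zeta_l)}\right]_{i,l=1}^s .$$
This choice is suggested by the antisymmetrization identities of [5]. The following properties are read off from the definition.

- $\mathfrak I$ is antisymmetric, and it is $O(z_i^{s-2})$ as $z_i\to\infty$.
- Its only poles are simple ones at $z_i=\zeta_l$.
- For $m\ne i$, its residue at $z_i=\zeta_l$ is regular at $z_m=\zeta_l$ and divisible by $c(z_m,\zeta_l)$.

For an antisymmetric polynomial $F$, define
$$\mathcal L(F)=\frac1{s!}\int_{(\gamma-\Gamma)^s}d\vec z\ \frac{\mathfrak I(\vec z)\,F(\vec z)}{\prod_{i\ne l}c(z_i,z_l)}\prod_i\Big(\frac{\zeta_i}{z_i}\Big)^r .$$
Put $\rho(z)=z^r\prod_lc(\zeta_l,z)$. For $\vec z,\vec v\in\mathbb C^j$, put
$$\mathfrak H(\vec z,\vec v)=\frac{\prod_{i,l}c(z_i,v_l)\,c(v_l,z_i)}{\prod_{i\ne l}c(z_i,z_l)\prod_{i,l}c(v_i,v_l)}\,\det\left[\frac1{(z_i-v_l)\,c(z_i,v_l)}\right]_{i,l=1}^j. \tag{2.2}$$

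**Lemma 2.2.** *We have*
$$\mathcal L(F)=\sum_{j=0}^s\frac{(-1)^j}{j!}\sum_{\vec v}\int_{\Gamma^j}d\vec z\ \mathfrak H(\vec z,\vec v)\,F\big(\vec\zeta\,|_{\vec v\to\vec z}\big)\prod_{i=1}^j\frac{\rho(v_i)}{\rho(z_i)}. \tag{2.3}$$
*Here $\vec v$ runs over the subsequences of $\vec\zeta$ of length $j$, and $\vec\zeta\,|_{\vec v\to\vec z}$ is obtained from $\vec\zeta$ by replacing each $v_i$ with $z_i$.*

*Proof.* The integrand of $\mathcal L(F)$ is symmetric. Place $j$ variables on $\Gamma$ and evaluate the other integrals by residues. These are taken at distinct points $\zeta_m$, $m\in J$. Let $\vec v$ list the unused points. Each set $J$ arises in $\binom sj(s-j)!=s!/j!$ ways.

By symmetry we may take the residues at $z_m=\zeta_m$, $m\in J$, and rename the remaining variables $z_1,\dots,z_j$. The residue of $\mathfrak I/\prod_{i\ne l}c(z_i,z_l)$ is then
$$\frac{\prod_{i,l}c(z_i,v_l)}{\prod_{i\ne l}c(z_i,z_l)}\det\left[\frac1{(z_i-v_l)c(z_i,v_l)}\right]\prod_{i=1}^j\prod_{m\in J}\frac{c(\zeta_m,v_i)}{c(\zeta_m,z_i)} .$$
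Extending the last product to all $m$, and compensating for the added factors, gives (2.3). ∎

**Proposition 2.3.** *For $1\le r_1<\dots<r_s$, we have $\mathcal L(\Psi_{\vec r})=\Psi_{\vec r}(\vec\zeta)\,\mathbf 1_{r_s\le r}$.*

*Proof.* Suppose first that $r_s\le r$. For $j\ge1$, the integrand in (2.3) is holomorphic in $|z_1|\ge3$. At infinity, $\mathfrak H$ is bounded, $\rho$ has degree $r+s$, and $\Psi_{\vec r}$ has degree at most $r_s+s-2$. So the integrand is $O(z_1^{-2})$, and only the term $j=0$ survives.

Now suppose that $r_s>r$. By antisymmetry, $\mathcal L(\Psi_{\vec r})$ is a constant multiple of
$$\int_{(\gamma-\Gamma)^s}d\vec z\ \frac{\mathfrak I(\vec z)}{\prod_{i<l}c(z_l,z_i)}\prod_iz_i^{r_i-r-1}.$$
Split the first $s-1$ contours into their two pieces, and evaluate the integrals over $\gamma$ by residues. In each resulting term, each of $z_1,\dots,z_{s-1}$ either equals some $\zeta_l$ or runs over $\Gamma$.

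The $z_s$ integral is minus the sum of the residues between $\gamma$ and $\Gamma$. There is no pole at 0. The only poles in this region are at $z_s=1/(1-z_m)$ with $z_m\in\Gamma$, and they are simple for almost every choice of the other variables.

As in the proof of [18, Theorem 1.2], we show that each of these residues integrates to zero in $z_m$. Two kinds of denominators could vanish in $|z_m|\ge3$. The factors $c(z_s,z_i)=(z_i-z_m)/(1-z_m)$ with $z_i\in\Gamma$ are cancelled because $\mathfrak I$ is antisymmetric. The factors $c(z_m,\zeta_l)$ are cancelled by the third property of $\mathfrak I$. So the residue is holomorphic in $|z_m|\ge3$.

As $z_m\to\infty$, the growth $O(z_m^{s-2})$ of $\mathfrak I$ is offset by the $s-2$ denominators linking $z_m$ to the $z_i$ with $i\neq m,s$. The factors $c(z_s,z_i)$ tend to 1. Taking the residue contributes $1/(z_m-1)$, and the monomials contribute $O(z_m^{r_m-r_s})$. The residue is therefore $O(z_m^{-2})$, and its integral over $\Gamma$ vanishes. ∎

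Together with (2.1), this gives
$$E_N(s,p)=\lim_{\vec\zeta\to(1,\dots,1)}\mathcal L(\Xi)/\Xi(\vec\zeta). \tag{2.4}$$

## 3. Series formula

To take the limit in (2.4), we write the sum over $\vec v$ in (2.3) as a contour integral. The function
$$X(z)=z+\sigma z+\sigma^2z=z+1-\frac1z+\frac1{1-z}$$
is invariant under $\sigma$. Every invariant rational function with poles only at $0,1,\infty$ is a polynomial in $X$. Direct computation gives
$$X(z)-X(v)=\frac{(z-v)\,c(z,v)\,c(v,z)}{z(1-z)\,v(1-v)},\qquad c(v,z)=v\,(z-\sigma v). \tag{3.1}$$

Let $\mathcal M_n$ be the space of functions $f_0(X(z))+zf_1(X(z))$, where $f_0,f_1$ are polynomials of degree at most $n$. For two such functions $f$ and $g$,
$$f(v)g(\sigma v)-g(v)f(\sigma v)=(\sigma v-v)\,(f_0g_1-g_0f_1)(X(v)). \tag{3.2}$$
Define $I_n(z)=(z-1)^{n+1}z^{-n}h_{n+1}(z)$ and
$$W(z,u)=I_{N-1}(z)I_N(u)-I_N(z)I_{N-1}(u)=-(\sigma z)^N(\sigma u)^NH_-(z,u).$$
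The next lemma rests on Stroganov's three-term relation [21], for which we include a proof.

**Lemma 3.1.** *For $0\le l\le n$, the span of $I_l,\dots,I_n$ is the set of $f\in\mathcal M_n$ that vanish at 1 to order at least $l+1$. Moreover,*
$$W(v,\sigma v)=(-1)^N\eta\,(\sigma v-v),\qquad\text{that is,}\qquad H_-(v,\sigma v)=\eta\,c(v,v)\,v^{N-1}. \tag{3.3}$$

*Proof.* Consider
$$f(z)=\int_1^z\left[\frac{u(u-1)(u-z)}{z(1-z)}\right]^ndu .$$
Substituting $u=1+(z-1)\xi$ and using the beta integral and (1.1), we see that $f$ is a nonzero multiple of $I_n$.

The substitutions $u\mapsto z(1-u)$ and $u\mapsto1-(1-z)u$ show that $zf(\sigma z)$ and $(1-z)f(\sigma^2z)$ are the integrals of the same integrand from 1 to 0 and from 0 to $z$. Hence
$$f(z)=zf(\sigma z)+(1-z)f(\sigma^2z).$$
This says that the three points $(u,f(u))$ with $u\in\{z,\sigma z,\sigma^2z\}$ are collinear. The slope $f_1=(f(z)-f(\sigma z))/(z-\sigma z)$ and the intercept $f_0=f-zf_1$ are therefore invariant. Their only poles are at $0,1,\infty$, so they are polynomials in $X$. Since $f_1=O(z^n)$ at infinity and $f_0=O(z^{-n})$ at 0, both have degree at most $n$. Thus $I_n\in\mathcal M_n$.

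The $2n+2$ functions $X^n,\dots,X,1,I_0,\dots,I_n$ have orders $-n,\dots,n+1$ at $z=1$. They therefore form a basis of $\mathcal M_n$, and the first claim follows.

As $v\to1$, we have $W(v,\sigma v)\to(-1)^{N+1}\eta$ and $X(v)\to\infty$. So the polynomial in (3.2) is constant, which gives (3.3). ∎

The functions $I_n(z)/(z-1)^{N-s}$, for $N-s-1\le n\le N$, vanish at 1 to the exact orders $0,\dots,s+1$. It follows that, for $\vec\zeta$ close to $(1,\dots,1)$, there are unique functions
$$P\in I_{N-1}+\operatorname{span}(I_{N-s-1},\dots,I_{N-2}),\qquad Q\in I_N+\operatorname{span}(I_{N-s-1},\dots,I_{N-2})$$
that vanish at every $\zeta_m$, and that $P\to I_{N-1}$ and $Q\to I_N$ in the limit. Indeed, write the vanishing conditions for $P/(z-1)^{N-s}$ and $Q/(z-1)^{N-s}$ in terms of divided differences. The resulting linear systems converge to an invertible triangular system with zero right-hand side.

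Set
$$W_\zeta(z,u)=P(z)Q(u)-Q(z)P(u),\qquad \mathcal K_\zeta(z,v)=\frac{W_\zeta(z,\sigma v)\,X'(v)}{(X(z)-X(v))\,W_\zeta(v,\sigma v)} .$$
Let $\mathcal K$ be the same kernel with $W$ in place of $W_\zeta$.

**Lemma 3.2.** *Let $z\in\Gamma$, and let $\vec\zeta$ be close to $(1,\dots,1)$. Inside $\gamma$, the function $v\mapsto(v-1)^{N+1-s}\mathcal K_\zeta(z,v)$ has only simple poles at the $\zeta_m$. The functions $\psi_m(z)=\operatorname{Res}_{v=\zeta_m}\mathcal K_\zeta(z,v)$ lie in the span of $I_{N-s},\dots,I_{N-1}$ and satisfy $\psi_m(\zeta_l)=\mathbf 1_{l=m}$.*

*Proof.* By (3.2), $W_\zeta(v,\sigma v)=(\sigma v-v)D(X(v))$ for a polynomial $D$. By (3.3) and continuity, $D\ne0$. As $v\to1$ the left side is $O((v-1)^{-s})$, so $\de D\le s$, where $\de$ denotes the degree. Also $D$ vanishes at the $s$ distinct points $X(\zeta_m)$. Hence $D$ has degree exactly $s$, and these are all its zeros.

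We have $X(v)\ne X(z)$ inside $\gamma$, because $z$, $\sigma z$ and $\sigma^2z$ lie outside $\gamma$. At $v=1$, the factors $W_\zeta(z,\sigma v)$, $1/W_\zeta(v,\sigma v)$ and $X'(v)/(X(z)-X(v))$ have orders at least $-N$, $s$ and $-1$. This proves the first claim.

The function $W_\zeta(\cdot,\sigma\zeta_m)\in\mathcal M_N$ vanishes at both $\zeta_m$ and $\sigma\zeta_m$. So both of its coefficient polynomials vanish at $X(\zeta_m)$. Dividing it by $X-X(\zeta_m)$ gives an element of $\mathcal M_{N-1}$ of order at least $N-s+1$ at 1. By Lemma 3.1, $\psi_m$ lies in the stated span.

Clearly $\psi_m(\zeta_l)=0$ for $l\ne m$. Since $P$ and $Q$ vanish at $\zeta_m$, the derivative of $W_\zeta(v,\sigma v)$ at $v=\zeta_m$ equals the derivative of $W_\zeta(z,\sigma\zeta_m)$ at $z=\zeta_m$. This gives $\psi_m(\zeta_m)=1$. ∎

**Proposition 3.3.** *With $\Omega(z)=z^{p-s-1}(z-1)^{s-N-1}$,*
$$E_N(s,p)=\sum_{j=0}^s\frac{(-1)^j}{j!^2}\int_{\Gamma^j}d\vec z\int_{\gamma^j}d\vec v\ \det[\mathcal K(z_i,v_l)]_{i,l=1}^j\ \mathfrak H(\vec z,\vec v)\prod_{i=1}^j\frac{\Omega(z_i)}{\Omega(v_i)}. \tag{3.4}$$

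*Proof.* Let $\mu(z)=z^{N-1}(z-1)^{s-N-1}$. Then $\Xi(\vec z)=\prod_i\mu(z_i)\,\det[I_{N-s+l-1}(z_i)]$. By Lemma 3.2, the $\psi_m$ form a basis of the span of these $I_n$. Hence, for $\vec v=(\zeta_{m_1},\dots,\zeta_{m_j})$,
$$\frac{\Xi(\vec\zeta\,|_{\vec v\to\vec z})}{\Xi(\vec\zeta)}=\det[\psi_{m_l}(z_i)]_{i,l=1}^j\prod_{i=1}^j\frac{\mu(z_i)}{\mu(v_i)} .$$
Insert this into (2.3). By Lemma 3.2 and the residue theorem, the sum over $\vec v$ equals $\frac1{j!}\int_{\gamma^j}d\vec v$ of the same expression with $\det[\mathcal K_\zeta(z_i,v_l)]$ in place of $\det[\psi_{m_l}(z_i)]$. Repeated points contribute nothing, because the determinant then vanishes.

The contours no longer depend on $\vec\zeta$. On them, $\mathcal K_\zeta\to\mathcal K$ and $\mu/\rho\to\Omega$ uniformly. The result follows from (2.4). ∎

## 4. Pfaffian formula

The double product in (2.2) is the counterpart of the product of the factors $\mathfrak h$ in [18]. A pointwise bound on it would cost $C^{j^2}$, which is too much for asymptotics. We remove it with the following identity.

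**Lemma 4.1** (Okada [17]). *Let $\xi_i,f_i,g_i$, $1\le i\le2j$, be indeterminates. In the determinants below, $i$ runs over the odd indices and $l$ over the even ones. Then*
$$\det\left[\frac{f_l-f_i}{\xi_i-\xi_l}\right]\det\left[\frac{g_l-g_i}{\xi_i-\xi_l}\right]=\det\left[\frac1{\xi_i-\xi_l}\right]\operatorname{Pf}\left[\frac{(f_l-f_i)(g_l-g_i)}{\xi_i-\xi_l}\right]_{i,l=1}^{2j}.$$

This combines two formulas from [17]. Let $V(f)$ be the determinant with rows $(1,\xi_i,\dots,\xi_i^{j-1},f_i,f_i\xi_i,\dots,f_i\xi_i^{j-1})$. Up to sign, the first determinant equals $V(f)/\prod_{i\text{ odd},\,l\text{ even}}(\xi_i-\xi_l)$, and the Pfaffian equals $V(f)V(g)/\Delta(\vec\xi)$. Cauchy's formula then gives the lemma up to sign. The sign is fixed by letting $\xi_{2i}\to\xi_{2i-1}$ for all $i$.

*Proof of Theorem 1.2.* By Cauchy's formula and (3.1),
$$\frac{\det[1/(z_i-v_l)]}{\det[1/(X(z_i)-X(v_l))]}=\frac{\prod_{i,l}c(z_i,v_l)c(v_l,z_i)}{\prod_{i\ne l}c(z_i,z_l)c(v_i,v_l)}\prod_i\frac1{z_i(1-z_i)v_i(1-v_i)} .$$
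Put $a_l=\sigma v_l$, so that $X(a_l)=X(v_l)$. Using (3.1) again,
$$\mathfrak H(\vec z,\vec v)=\frac{\det[1/(z_i-v_l)]}{\det[1/(X(z_i)-X(a_l))]}\,\det\left[\frac{a_l-z_i}{X(z_i)-X(a_l)}\right]\prod_l\frac1{a_l-v_l} .$$

Apply Lemma 4.1 at the points $\vec u=(z_1,a_1,\dots,z_j,a_j)$, with $\xi=X(u)$, $f=I_N(u)/I_{N-1}(u)$ and $g=u$. With $\nu(u)=u(1-u)(\sigma u)^N$, we have
$$\frac{W(u,u')(u'-u)}{X(u)-X(u')}=\eta\,\nu(u)\nu(u')K_-(u,u'),\qquad \frac{X'(v)}{(\sigma v-v)^2}=\frac1{(1-v)^2}.$$
Together with (3.3), this gives
$$\det[\mathcal K(z_i,v_l)]\,\mathfrak H(\vec z,\vec v)=\operatorname{Pf}[K_-(u_i,u_l)]_{i,l=1}^{2j}\ \det\left[\frac1{z_i-v_l}\right]\prod_i\frac{(-1)^N\nu(z_i)\nu(a_i)}{(1-v_i)^2}. \tag{4.1}$$

The Pfaffian is antisymmetric in the $z_i$. In (3.4) we may therefore replace $\det[1/(z_i-v_l)]$ by $j!\prod_i1/(z_i-v_i)$. Substituting $v=1/(1-a)$, the factor attached to each pair becomes
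$$\frac{(-1)^N\nu(z)\nu(a)\,\Omega(z)}{(1-v)^2\,\Omega(v)\,(z-v)}\,dv=\frac{(1-a)^p}{a^s}\cdot\frac{z^{p-N}(1-1/z)^s}{c(z,a)}\,da .$$
Next substitute $z=1/b$ and restore the positive orientation. The pair factor becomes
$$-b^{N-1}\,\frac{(1-a)^p(1-b)^s}{a^sb^p(1-a-b)}\,da\,db,$$
where $|b|=1/3$ and $a$ runs over a circle around 0 contained in $|a|\le1/9$.

Absorb $-b_i^{N-1}$ into the corresponding row and column of the Pfaffian. Since $h_n(1/b)=b^{1-n}h_n(b)$, we have $H_-(1/b,a)=b^{-N-1}H_+(b,a)$, and
$$(bb')^{N-1}K_-(1/b,1/b')=-K_-(b,b'),\qquad -b^{N-1}K_-(1/b,a)=K_+(b,a)+\frac{(ab)^N}{a+b-ab}. \tag{4.2}$$

In each term of the Pfaffian, each variable occurs in exactly one entry. A term that contains the last fraction in (4.2) is holomorphic in $a$ inside its contour, because $s\le N$ and $|b/(1-b)|\ge1/4$. That fraction may therefore be dropped.

Finally, apply (3.3) with $v=1/b$ and with $v=a$. This gives
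$$H_+(b,a)=\eta\,(1-ab)\qquad\text{when }a+b=1, \tag{4.3}$$
$$H_+(b,a)=\eta\,(1-a-b)(ab)^N\qquad\text{when }a+b-ab=0. \tag{4.4}$$
By (4.4), $K_+$ has a pole only along $a+b=1$. All contours can now be shrunk to 0, and we obtain (1.2). ∎

## 5. Asymptotics for the frozen boundary

Fix $\theta$, and write $x=x(\theta)$, $y=y(\theta)$ and $\bar\theta=1-\theta$. A bar on any other object means that $(\theta,s,p)$ is replaced by $(\bar\theta,p,s)$. This replacement does not change $\delta$ or $t$. Constants $C,\kappa>0$ do not depend on $N$ or $j$.

The line $u\mapsto1-x+(x-y)u$ is the tangent to $R$ at $\theta$, and $R''=3/(4R^3)$. Hence
$$x'(\theta)=\theta R''(\theta)>0,\qquad y'(\theta)=-\bar\theta R''(\theta)<0,\qquad 0<x,y<\tfrac12 .$$
In the unit disc, define $g$ and $S$ by
$$g(0)=0,\qquad g'(u)=\frac{1-R(u)}{u(1-u)},\qquad S(u)=g(u)+y\log(1-u)-x\log u .$$
Then $u(1-u)S'(u)=1-x+(x-y)u-R(u)$. So $\theta$ is a double critical point of $S$, and
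$$N\big(S(u)-S(\theta)\big)=-\frac{(u-\theta)^3}{3\delta^3}\big(1+O(|u-\theta|)\big). \tag{5.1}$$

**Lemma 5.1.** *For $M\in\{N,N+1\}$, we have $h_M'/h_M=Ng'+O(1)$, uniformly on compact subsets of the unit disc.*

*Proof.* Let $n=M-1$ and $h=h_M$. The sum in (1.1) is the coefficient of $\xi^n$ in $((1-\xi)(1-z\xi))^{-n-1}$. At $z=e^{2\mathrm i\varphi}$ it equals $e^{\mathrm in\varphi}C_n^{(n+1)}(\cos\varphi)$, where $C_n^{(n+1)}$ is a Gegenbauer polynomial. So all zeros of $h$ lie on the unit circle. It follows that $m=h'/(nh)$ and $m'$ are locally bounded in the disc, uniformly in $n$.

By (1.1), $u(1-u)h''-2(n+u)h'+n(n+1)h=0$. Therefore
$$\big(1-u(1-u)m\big)^2=R^2+O(1/n).$$
The function $R$ has no zeros in the disc, and $1-u(1-u)m$ equals $R$ at 0. Hence $1-u(1-u)m=R+O(1/n)$. Divide by $u(1-u)$, using the maximum principle near 0. ∎

**Lemma 5.2.** *The function $\varphi\mapsto\operatorname{Re}S(\theta e^{\mathrm i\varphi})$ is strictly decreasing on $[0,\pi]$.*

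*Proof.* Its derivative is $-\operatorname{Im}F(\theta e^{\mathrm i\varphi})$, where
$$F(u)=uS'(u)+x=\frac{1-R(u)-yu}{1-u}.$$
Since $F'(0)=\frac12-y>0$, it suffices to show that $F$ takes no real value on $\{|u|\le\theta,\ \operatorname{Im}u>0\}$.

Suppose that $F(u)=\xi\in\mathbb R$ with $u$ nonreal, and put $A=1-\xi$ and $B=\xi-y$. Then $R(u)=A+Bu$, so
$$(1-B^2)u^2-(1+2AB)u+1-A^2=0 .$$
The discriminant $4(A^2+AB+B^2)-3$ must be negative. This forces $B^2<1$. It also forces $x<\xi<1+y-x$, because the discriminant vanishes at these two endpoints.

Consider $q(\xi)=(1-A^2)-\theta^2(1-B^2)$, which is concave in $\xi$. It vanishes at $\xi=x$, where $\theta$ is the double root of the quadratic. At $\xi=1+y-x$ the values of $A$ and $B$ are interchanged, so $q=(1-(x-y)^2)(1-\theta^4)>0$ there. Thus $q>0$ between the endpoints, and
$$|u|^2=\frac{1-A^2}{1-B^2}>\theta^2 .\qquad ∎$$

Let $\mathfrak f(b)=(1-b)^sb^{-p}$, so that $\bar{\mathfrak f}(a)=(1-a)^pa^{-s}$ and $\mathfrak f(\theta)\bar{\mathfrak f}(\bar\theta)=1$. For $M\in\{N,N+1\}$, Lemma 5.1 gives
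$$e_M(b):=\frac{h_M(b)\mathfrak f(b)}{h_M(\theta)\mathfrak f(\theta)}=\exp\left\{N\big(S(b)-S(\theta)\big)+\tilde s\log\frac{1-b}{1-\theta}-\tilde p\log\frac b\theta+O(|b-\theta|)\right\}. \tag{5.2}$$
Put $\omega(b)=\exp\{-\kappa(\arg b)^2/\delta^2\}$, with $\kappa$ sufficiently small.

**Lemma 5.3.** *On the circle $|b|=\theta-\delta$ we have $|e_M(b)|\le C\omega(b)$. If $b=\theta-\delta\beta+o(\delta)$ with $\beta$ fixed, then $e_M(b)\to e^{\beta^3/3-t\beta}$.*

*Proof.* The limit follows from (5.1) and (5.2).

For the bound, write $b=\theta e^{-\varepsilon+\mathrm i\varphi}$, where $\varepsilon$ is of order $\delta$. Near $\theta$ we have $uS'(u)=-\kappa_0\log^2(u/\theta)\,(1+O(|u-\theta|))$ with $\kappa_0>0$. So, for small $\varphi_0$, for $|\varphi|\le\varphi_0$ and for $0\le\varepsilon'\le\varepsilon$,
$$\partial_{\varepsilon'}\operatorname{Re}S(\theta e^{-\varepsilon'+\mathrm i\varphi})\le\kappa_0\big(2\varepsilon'^2-\varphi^2/2\big).$$
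Integrating and using Lemma 5.2 gives $N\operatorname{Re}(S(b)-S(\theta))\le C-2\kappa\varphi^2/\delta^2$.

For $|\varphi|\ge\varphi_0$, Lemma 5.2 and continuity give the stronger bound $-\kappa'N$ for some $\kappa'>0$. The remaining terms in (5.2) are $O(1+|\varphi|/\delta)$. ∎

The poles of $K_-$ may obstruct moving the contours to these circles, so we subtract them first. When $c(b,b')=0$, we have $b'=\sigma b$, $c(b',b)=c(b,b)/b$ and $(1-b)(1-b')=-b'$. By (3.3), the function
$$G(b,b')=\mathfrak f(b)\mathfrak f(b')K_-(b,b')-\frac{(-1)^sb^{N-p}b'^{\,s-p}}{c(b,b')}+\frac{(-1)^sb'^{\,N-p}b^{s-p}}{c(b',b)} \tag{5.3}$$
is therefore a Laurent polynomial. Its natural size is
$$\Lambda=\mathfrak f(\theta)^2h_N(\theta)h_{N+1}(\theta)/\eta .$$
We also put
$$\lambda_1=h_N(\theta)h_{N+1}(\bar\theta)/\eta,\qquad \lambda_2=h_{N+1}(\theta)h_N(\bar\theta)/\eta .$$
These numbers are positive. By (4.3),
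$$\theta^2\lambda_1+\bar\theta^2\lambda_2=1-\theta\bar\theta,\qquad\text{and so}\qquad \Lambda\bar\Lambda=\lambda_1\lambda_2\le C. \tag{5.4}$$

**Lemma 5.4.** *Let $G_+(b,a)=(1-a-b)\,\mathfrak f(b)\bar{\mathfrak f}(a)K_+(b,a)$. For $|b|=|b'|=\theta-\delta$ and $|a|=\bar\theta-\delta$,*
$$|G(b,b')|\le C\Lambda\,\omega(b)\omega(b'),\qquad |G_+(b,a)|\le C\,\omega(b)\omega(a).$$
*If $b=\theta-\delta\beta+o(\delta)$ and $a=\bar\theta-\delta\alpha+o(\delta)$, then*
$$G_+(b,a)\to e^{\beta^3/3-t\beta+\alpha^3/3-t\alpha}.$$

*Proof.* We first show that the subtracted terms are exponentially small. On $|b|=|b'|=\theta$, the numerators in (5.3) have modulus $\theta^{N+s-2p}$. By (1.1), $h_N(0)^{1/N}\to16/27$. By Lemma 5.1,
$$N^{-1}\log\Lambda\to\chi(\theta):=\log\tfrac{16}{27}+2S(\theta).$$
We claim that
$$(1+y-2x)\log\theta<\chi(\theta). \tag{5.5}$$
Since $S'(\theta)=0$, we have $\chi'=2y'\log\bar\theta-2x'\log\theta>0$. Also $\chi(0+)=\log(16/27)$, and $\chi(1/2)=0$ by (5.4). If $\theta\ge1/2$, then (5.5) follows because its left side is negative. If $\theta<1/2$, then $x<y$ and $1+y-2x>1-x(1/2)=\sqrt3/2$. In that case (5.5) follows from $2^{-\sqrt3/2}<16/27$.

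For the term subtracted in $K_+$, on $|b|=\theta$ and $|a|=\bar\theta$ we have
$$|(ab)^N\mathfrak f(b)\bar{\mathfrak f}(a)|\le\bar\theta^{N-s}\theta^{N-p}(1+\theta)^s(1+\bar\theta)^p\le\bar\theta^{N-2s}\theta^{N-2p},$$
which is exponentially small.

Consequently, there is $\kappa'>0$ such that, uniformly on fixed neighbourhoods of these two tori,
$$\Lambda^{-1}c(b,b')c(b',b)\,G=b(1-b')e_N(b)e_{N+1}(b')-b'(1-b)e_{N+1}(b)e_N(b')+O(e^{-\kappa'N}),$$
$$(a+b-ab)\,G_+=\lambda_1b(1-a)e_N(b)\bar e_{N+1}(a)+\lambda_2a(1-b)e_{N+1}(b)\bar e_N(a)+O(e^{-\kappa'N}).$$
Note that $\omega\ge e^{-CN^{2/3}}$, so exponentially small errors are harmless.

At the critical points $(\theta,\theta)$ and $(\theta,\bar\theta)$, each of the factors $c(b,b')$, $c(b',b)$ and $a+b-ab$ equals $1-\theta\bar\theta>0$. In fixed small neighbourhoods of these points, the bounds and the limit therefore follow from Lemma 5.3 and (5.4).

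At every other point of the tori, Lemma 5.2 and (5.2) show that the right-hand sides above are exponentially small on a complex neighbourhood of fixed size. The functions $G$ and $G_+$ are holomorphic there. In the second variable, the prefactors on the left are products of at most two linear functions, with leading coefficients bounded away from 0. Apply the maximum principle on a small circle that stays a fixed distance from their zeros. This shows that $\Lambda^{-1}G$ and $G_+$ are exponentially small as well. ∎

*Proof of Theorem 1.3.* In (1.2), absorb $\mathfrak f(b_i)$ and $\bar{\mathfrak f}(a_i)$ into the rows and columns of the Pfaffian. We may then replace the diagonal blocks by $-G$ and $\bar G$. Indeed, each correction in (5.3) is holomorphic at 0 in one of its variables, and that variable occurs in no other entry of the same term.

Every term of the Pfaffian contains as many entries $G$ as entries $\bar G$. So we may divide the former by $\Lambda$ and multiply the latter by $\Lambda$. Now move the contours to $|b_i|=\theta-\delta$ and $|a_i|=\bar\theta-\delta$. No pole is crossed, and $|1-a-b|\ge2\delta$ on the new contours. The $j$th term of (1.2) becomes
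$$\frac{(-1)^j}{j!}\int d\vec a\,d\vec b\ \operatorname{Pf}\begin{bmatrix}-\Lambda^{-1}G(b_i,b_l)&\dfrac{G_+(b_i,a_l)}{1-a_l-b_i}\\[2mm]-\dfrac{G_+(b_l,a_i)}{1-a_i-b_l}&\Lambda\bar G(a_i,a_l)\end{bmatrix}_{i,l=1}^j\prod_{i=1}^j\frac1{1-a_i-b_i}.$$

By Lemma 5.4 and (5.4), each entry is bounded by $C\delta^{-1}$ times the weights $\omega$ of its two variables. For the diagonal blocks this holds without the factor $\delta^{-1}$. Hadamard's inequality then bounds the integrand by
$$(2j)^{j/2}\,C^j\,\delta^{-2j}\prod_i\omega(a_i)\omega(b_i).$$
The integral of $\omega$ over each circle is $O(\delta)$. So the $j$th term is at most $C^j(2j)^{j/2}/j!$, which is summable and does not depend on $N$.

Rescale the angles by $\delta$. Then $b_i=\theta-\delta\beta_i+o(\delta)$ and $a_i=\bar\theta-\delta\alpha_i+o(\delta)$, with $\alpha_i,\beta_i\in1+\mathrm i\mathbb R$. The diagonal blocks disappear in the limit, and the Pfaffian becomes a determinant. By dominated convergence,
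$$\lim_{N\to\infty}E_N(s,p)=\sum_{j\ge0}\frac{(-1)^j}{j!}\int_{(1+\mathrm i\mathbb R)^{2j}}d\vec\alpha\,d\vec\beta\ \det\left[\frac1{\beta_i+\alpha_l}\right]_{i,l=1}^j\prod_{i=1}^j\frac{e^{\alpha_i^3/3+\beta_i^3/3-t(\alpha_i+\beta_i)}}{\alpha_i+\beta_i},$$
with the lines oriented upwards.

Finally, write $e^{-t(\alpha+\beta)}/(\alpha+\beta)=\int_t^\infty e^{-\xi(\alpha+\beta)}\,d\xi$, an ordinary real integral. The Airy kernel is
$$K_{\rm Ai}(\xi,\xi')=\int_{(1+\mathrm i\mathbb R)^2}d\alpha\,d\beta\ \frac{e^{\beta^3/3-\xi\beta+\alpha^3/3-\xi'\alpha}}{\alpha+\beta}.$$
So the series above is the Fredholm expansion of $\det(I-K_{\rm Ai})_{L^2(t,\infty)}=F_{\rm GUE}(t)$. ∎
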